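# Twin primes and Goldbach's problem under an Elliott–Halberstam hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the primes, and products of at most eight primes, have level of distribution $x^{1-(\log x)^{-\varepsilon}}$ for some $\varepsilon>0$. We prove that the Hardy–Littlewood formula for twin primes then holds, with any power of $\log x$ saved in the error term. Given also a mild zero-free region for Dirichlet $L$-functions, we obtain the asymptotic formula in the binary Goldbach problem for every large even integer. The main tool is an unconditional form of Bombieri's asymptotic sieve that saves every power of $\log x$.

## 1. Introduction

Goldston, Pintz and Yıldırım [6] showed that the Elliott–Halberstam conjecture (EH) gives infinitely many prime gaps of size at most 16. Their Question 4 asks whether their method can deduce the twin prime conjecture from EH. The main results to date are as follows.

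- Unconditionally, Zhang [20] and Maynard [11] proved that bounded gaps exist. Polymath [15] obtained the bound 246 and Stadlmann [16] obtained 240. Further claimed improvements are listed in [10].
- EH gives the bound 12 [11]. Its generalization to Dirichlet convolutions (GEH) gives 6, and the parity obstruction prevents purely sieve-theoretic arguments from doing better [15].
- Under EH, Bombieri's asymptotic sieve [1] determines the number of twin primes only up to an unknown factor in $[0,2]$.
- Murty and Vatwani [13] obtain twin primes, and Huang and Li [8] obtain Goldbach representations, from EH together with an equidistribution hypothesis on a *correlation* such as $\Lambda(n)\mu(N-n)$. Heath-Brown [7] obtains twin primes from the existence of Siegel zeros.

We show that no hypothesis on correlations is needed if the level of distribution tends to 1 at a modest rate. Write $\theta(n)=\log n$ for prime $n$ and $\theta(n)=0$ otherwise, and put
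$$\Delta(g;q,a)=\sum_{n\equiv a\ (q)}g(n)-\frac1{\varphi(q)}\sum_{(n,q)=1}g(n).$$

**Hypothesis H($\varepsilon$).** *Fix any $A,B>0$. Let $1\le r\le 8$, and let $I_1,\dots,I_r\subset[x^{1/20},x]$ be intervals with $\prod\sup I_i\le x$. Let $\chi_1=1$, and let $\chi_2,\dots,\chi_r$ be Dirichlet characters of modulus at most $(\log x)^B$. Then $g=(\theta\chi_11_{I_1})*\dots*(\theta\chi_r1_{I_r})$ satisfies*
$$\sum_{q\le x^{1-(\log x)^{-\varepsilon}}}\ \max_{(a,q)=1}|\Delta(g;q,a)|\ll_{A,B}\frac{x}{(\log x)^A}.$$

With the level $x^{1-\delta}$ for fixed $\delta>0$, this would be a special case of EH and GEH. Only the range of $q$ has been changed.

For large shifts we also use the following condition.

**Condition (Z).** *For each fixed $B$ and all large $Q$, no Dirichlet $L$-function of modulus at most $Q$ vanishes in the region $\Re s\ge 1-B\log\log Q/\log Q$, $|\Im s|\le Q$.*

Any fixed zero-free half-plane implies (Z). In particular, (Z) follows from the recently announced quasi-Riemann hypothesis [14].

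Let $\nu_p$ be the number of solutions of $n(\kappa n+h)\equiv0 \pmod p$, and put $\mathfrak S(\kappa,h)=\prod_p(1-\nu_p/p)(1-1/p)^{-2}$.

**Theorem 1.** *Assume H($\varepsilon$) for some $\varepsilon\in(0,1)$. Fix an integer $\kappa\ne0$ and $A,B>0$, and let $\mathcal I=\{0<t\le x:\kappa t+h>0\}$. Then*
$$\sum_{n\in\mathcal I}\Lambda(n)\Lambda(\kappa n+h)=\mathfrak S(\kappa,h)\,|\mathcal I|+O\Big(\frac{x}{(\log x)^A}\Big)$$
*uniformly for $0<|h|\le(\log x)^B$. If (Z) also holds, the formula is uniform for $0<|h|\le x$.*

**Corollary 2.** *Under H($\varepsilon$) there are infinitely many twin primes and infinitely many Sophie Germain primes, and every positive even number occurs infinitely often as a gap between consecutive primes. Under H($\varepsilon$) and (Z), every sufficiently large even integer $N$ is a sum of two primes.*

For consecutive primes, use the sieve bound $O(x/\log^3x)$ for prime triples. For Goldbach's problem, take $\kappa=-1$ and $h=x=N$.

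**Scope.** These results are conditional, and we do not claim that H($\varepsilon$) follows from the usual GEH. The known counterexamples to EH [3, 4] involve progressions with $\exp(O((\log\log x)^2))$ terms. Ours have at least $\exp((\log x)^{1-\varepsilon})$ terms, and $\varepsilon$ may be as small as we please.

The recent preprints [17, 18, 19] study two-point correlations of multiplicative functions, and multiplicative functions at shifted primes. They also pass through a determinant equation, which they reach by extracting small prime factors. It may be possible to combine such estimates with Bombieri's sieve to get conditional results for a fixed shift. Our argument is independent of them, saves every power of $\log x$, and allows the shifts of size $x$ that Goldbach's problem requires.

**Method.** The proof has three steps.

1. Against a well-distributed sequence, a prime may be exchanged for minus a product of two primes of prescribed sizes. This is Bombieri's principle. We prove it with arbitrary logarithmic savings, and we show that twisting one of the two factors by a nonprincipal character gives a negligible sum (§4).
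2. The error term in Theorem 1 then becomes a sum over $ad-bc=h$. We make $c,d$ longer than $a,b$ by a power $K$ of $\log x$. Cauchy's inequality leads to the equations $c'd-cd'=jh$ with $c\equiv c'\pmod j$ and $|j|\ll K$. Step 1 removes the congruence (§6).
3. The single shift $h$ has now become an average over the shifts $jh$. This average is bounded by a moment of a Dirichlet polynomial, which we estimate by using step 1 again (§5).

Step 2 passes to different integers and different shifts. This is where the argument leaves the setting of the parity obstruction in [15].

## 2. Notation and standard tools

Decreasing $\varepsilon$ weakens the hypothesis, so we assume $\varepsilon\le1/2$. Put
$$L=\log x,\qquad \eta=L^{-\varepsilon},\qquad y=x^{3\eta},\qquad u=(\log L)^2,\qquad z=y^{1/u}.$$
An integer is *rough* if it has no prime factor below $z$. Let $\rho$ be the indicator function of the rough integers, and let $\theta^\sharp=\rho\prod_{p<z}(1-1/p)^{-1}$.

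Exponents in expressions $L^{O(1)}$ are fixed, and all estimates are uniform once they are fixed. We write $O(L^{-\infty})$ for a quantity that is $O(L^{-A})$ for every fixed $A$. Both $e^{-u/4}$ and $1/z$ are of this kind. A character is *small* if its modulus is $L^{O(1)}$.

We use the Siegel–Walfisz theorem and the following results.

**Fundamental lemma** [9, Lemma 6.3]. For $Y=z^s$ with $s\ge1$, there are weights $|\lambda_d^\pm|\le1$, supported on divisors $d\le Y$ of $\prod_{p<z}p$, such that $\lambda^-*1\le\rho\le\lambda^+*1$ and
$$\sum_d\lambda^\pm_dg(d)=(1+O(e^{-s}))\prod_{p<z}(1-g(p)).$$
Here $g$ is any multiplicative function with $g(p)\in\{0,1/p,2/p\}$ and $g(p)<1$.

**Mean values and large values** [12, Chapters 6 and 8]. Let $F(t,\psi)=\sum_{n\le N}a_n\psi(n)n^{it}$ and $T\ge1$. Then
$$\sum_{\psi\bmod q}\int_{-T}^T|F(t,\psi)|^2dt\ll(N+qT)\sum|a_n|^2.\tag{2.1}$$
Take $R$ pairs $(t_i,\psi_i)$ with $|t_i|\le T$ that are *well spaced*, meaning that $|t_i-t_j|\ge1$ whenever $i\ne j$ and $\psi_i=\psi_j$. Then
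$$\sum_i|F(t_i,\psi_i)|^2\ll\big(N+R\sqrt{qT}\big)(\log 2qT)^2\sum|a_n|^2.\tag{2.2}$$

**Zero-free region.** Let $\psi$ be a small character and let $B$ be fixed. The Vinogradov–Korobov region and Siegel's theorem give, for large $x$,
$$L(s,\psi)\ne0\qquad\text{for }\ \Re s\ge1-\frac{B\log L}{L},\quad|\Im s|\le x^3.\tag{2.3}$$
Under (Z), this holds for all moduli up to $x^2$.

## 3. Null functions and distributed functions

All arithmetic functions, including convolutions, are restricted to $n\le x^2$. The norm $\|F\|=\sum_n|F(n)|/n$ satisfies $\|F*G\|\le\|F\|\,\|G\|$.

A function is of *Type I* if, for some fixed $B$, it has the form
$$n\mapsto\sum_{dl=n}w_d(l),$$
where each $w_d$ is a linear combination of functions $\chi1_I$ whose coefficients have absolute sum at most $(L\tau(d))^B$. Here $\chi$ has modulus at most $L^B$, and $I\subset(y,\infty)$ is an interval.

We write $F=O^*(M)$ if $F$ is a Type I function plus a function of norm $O(M)$. By convexity, uniform bounds of this kind may be integrated against a measure of total mass at most $L^{O(1)}$.

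We call $F$ **null** if $F=O^*(L^{-A})$ for every fixed $A$, where $B$ may depend on $A$. We write $F\equiv G$ if $F-G$ is null. If $F$ is null and $|H|\le(L\tau)^{O(1)}$, then $F*H$ is null.

**Lemma 3.** *Let $\chi$ be small. Let $\omega$ be supported in $(y^2,x^2]$, with supremum and total variation at most $L^{O(1)}$. Then $\rho\chi\omega$ is null.*

*Proof.* Take sieve weights of level $y$. Then
$$\sum_{y^2<n\le x^2}\frac{((\lambda^+-\lambda^-)*1)(n)}n\ll Le^{-u}+\frac1y.$$
So we may replace $\rho$ by $\lambda^+*1$. The resulting function is $\sum_{dl=n}\lambda_d^+\chi(d)\chi(l)\omega(dl)$, in which $l>y$. It is of Type I by partial summation. ∎

We call $g$ **distributed** if it is supported on rough integers up to $xL^{O(1)}$, is bounded pointwise by $L^{O(1)}$, and satisfies
$$\sum_{q\le x/\sqrt y}E(q)\ll xL^{-\infty},\qquad E(q)=\max_{(a,q)=1}\max_{I}\Big|\sum_{m\in I,\ m\equiv a\ (q)}g(m)\Big|,$$
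where $I$ runs over intervals. This property survives multiplication by a function whose supremum and total variation are at most $L^{O(1)}$.

**Lemma 4.** *Fix nonzero integers $\kappa_1,\kappa_2$. If $F$ is null, $g$ is distributed and $0<|h|\le xL^{O(1)}$, then*
$$\sum_{\kappa_1n+\kappa_2m=h}F(n)g(m)\ll xL^{-\infty}.$$

*Proof.* For some fixed $B_0$ we have $|g|\le L^{B_0}$, and only $n\le xL^{B_0}$ occur. A remainder of norm $O(L^{-A})$ therefore contributes $O(xL^{2B_0-A})$. It remains to treat a Type I function, for which only $d\le xL^{B_0}/y$ occur.

The integer $h$ has $O(L)$ prime factors. So the $d$ that share a prime $p\ge z$ with $h$ contribute $O(xL^{O(1)}/z)$ trivially.

For any other $d$, consider a term $\chi1_I$ with $\chi$ of modulus $k$, and split $l$ into classes modulo $k|\kappa_2|$. In each class that yields solutions, $m$ runs over an interval in one class modulo $q=|\kappa_1|dk\le x/\sqrt y$. A prime dividing both $q$ and a rough $m$ would divide both $d$ and $h$. Hence only reduced classes contribute, and the total is
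$$\ll L^{O(1)}\sum_{q\le x/\sqrt y}\tau(q)^{O(1)}E(q).$$
This is $O(xL^{-\infty})$ by Cauchy's inequality and the trivial bound $E(q)\ll xL^{O(1)}/q$. ∎

A *bump* is a smooth function $U$ supported in an interval of length $O(1)$ inside $[L/19,2L]$, with $U^{(j)}\ll_jL^{B(j+1)}$ for some fixed $B$. Put
$$P[U](n)=\theta(n)U(\log n).$$
Between bumps, $*$ denotes convolution on $\mathbb R$. The next lemma is our only use of H($\varepsilon$).

**Lemma 5.** *Assume H($\varepsilon$). Let $U_1,\dots,U_r$ be bumps, with $r\le8$, whose supports have right endpoints of sum at most $L+O(\log L)$. Let $\chi_1,\dots,\chi_r$ be small characters, at least one of which is $1$. Put*
$$U=U_1*\dots*U_r,\qquad g=(P[U_1]\chi_1)*\dots*(P[U_r]\chi_r).$$

*(a) If some $\chi_i$ is nonprincipal, then $g$ is distributed.*

*(b) If every $\chi_i$ is $1$, then $g-\theta^\sharp U(\log\cdot)$ is distributed.*

*Moreover, $(\theta-\theta^\sharp)1_I$ is distributed for every interval $I\subset[\sqrt x,xL]$.*

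*Proof.* The fundamental lemma with level $y^{1/4}$ gives, for $(a,q)=1$ and $q\le x$,
$$\sum_{m\in I,\ m\equiv a\ (q)}\theta^\sharp(m)=\frac{|I|}{\varphi(q)}(1+O(L^{-\infty}))+O(Ly^{1/4}).\tag{3.1}$$
These errors are acceptable when summed over $q\le x/\sqrt y$. We apply H($\varepsilon$) at a scale $xL^{O(1)}\ge x$, where its level exceeds $x/\sqrt y$. The case $r=1$ and the prime number theorem give the last assertion.

For the rest, cut the range of each $\log p_i$ into intervals of length $\delta=L^{-B_1}$. This gives $O(\delta^{-r})$ boxes. In what follows, $B_0$ is independent of $B_1$. Each box has untwisted mass $\sum\prod\theta(p_i)\ll xL^{B_0}\delta^r$.

On each box the weight $1_I(p_1\cdots p_r)\prod U_i(\log p_i)$ is constant up to an error $O(L^{B_0}\delta)$. The exceptions are $O(\delta^{1-r})$ boundary boxes, on which the weight is $O(L^{B_0})$. Apply H($\varepsilon$) to every box, with the characters for the constant part and without them for the error. The condition $(m,q)=1$ may be dropped, since all the primes exceed $x^{1/20}$.

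Thus the sum of $g$ over $m\in I$, $m\equiv a\ (q)$ equals $\varphi(q)^{-1}\sum_{m\in I}g(m)$, with maximal errors that total $O(xL^{2B_0+1}\delta)$ over $q$. By the same dissection and Siegel–Walfisz, $\sum_{m\in I}g(m)$ is $0$ in case (a) and $\int_IU(\log t)\,dt$ in case (b), up to $O(xL^{2B_0}\delta)$. Now take $B_1$ large and use (3.1). ∎

## 4. The asymptotic sieve with arbitrary logarithmic savings

This section is unconditional. The preliminary removal of small primes follows Friedlander and Iwaniec [5]. Ford [2] showed that a fixed level below 1 does not suffice for Bombieri's asymptotic formulas.

**Theorem 6.** *Let $U,V$ be bumps.*

*(a) We have $P[U]*P[V]\equiv-P[U*V]$.*

*(b) If $\chi$ is small and nonprincipal, then $(P[U]\chi)*P[V]$ is null.*

*Proof.* In part (a), put $\chi=1$. Fix a large integer $k$, on which implied constants may depend. In this proof, products and powers of arithmetic functions mean Dirichlet convolutions, unless they are evaluated at $n$. Let $\partial$ be the derivation $(\partial F)(n)=F(n)\log n$.

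**Separation of variables.** Write $U(s)=s^k\int\widehat U(\alpha)e^{i\alpha s}d\alpha$, and likewise for $V$. For some $B$ independent of $k$,
$$\widehat U(\alpha),\ \widehat V(\alpha)\ll_jL^{B-k}(1+|\alpha|/L^B)^{-j}.\tag{4.1}$$
For real $\alpha,\beta$, put $\xi=i(\alpha-\beta)$ and
$$Z_1(n)=\rho(n)\chi(n)n^{i\alpha},\qquad Z_2(n)=\rho(n)n^{i\beta},\qquad\Lambda_j=Z_j^{-1}\partial Z_j.$$
Thus $\Lambda_j(n)=\Lambda(n)Z_j(n)$. Define
$$G=(\partial^k\Lambda_1)(\partial^k\Lambda_2),\qquad J=\Phi(\partial)\Lambda_2,\qquad\Phi(\ell)=\int_0^\ell s^k(\ell-s)^ke^{\xi s}ds.$$
Higher prime powers contribute $O(L^{-\infty})$ in norm. Apart from them,
$$(P[U]\chi)*P[V]=\iint\widehat U(\alpha)\widehat V(\beta)\,G\,d\alpha\, d\beta,\qquad P[U*V]=\iint\widehat U(\alpha)\widehat V(\beta)\,J\,d\alpha\, d\beta.$$

Trivially $\|G\|,\|J\|\ll L^{2k+2}$. By (4.1) we may restrict to $|\alpha|,|\beta|\le L^{B+1}$ and $|\xi|\ge L^{-k}$, at a cost $O(L^{3B+2-k})$ in norm. We shall show that $G+J$ in part (a), and $G$ in part (b), is
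$$O^*\big(L^{2k+2}\eta^{k/4}u^{O(1)}\big).\tag{4.2}$$
Integration then gives $O^*(L^{4B+2-\varepsilon k/4}u^{O(1)})$. Since $k$ is arbitrary, this proves the theorem.

Let $\widetilde Z_j$ be the restriction of $Z_j$ to $n\le y^2$. Lemma 3 and Mertens' theorem give, for fixed $i$,
$$\partial^iZ_j\equiv\partial^i\widetilde Z_j,\qquad\|\partial^i\widetilde Z_j\|\ll u(\eta L)^i,\qquad\|Z_j^{-1}\|\ll u/\eta.\tag{4.3}$$
Give $\partial^iZ_j$ degree $1$ and weight $i$. Give $\xi$ degree $0$ and weight $-1$. By induction, $Z_j^{i+1}\partial^i\Lambda_j$ is a polynomial in $Z_j$ and its derivatives, homogeneous of degree $i+1$ and weight $i+1$.

**Case 1: $\chi$ is nonprincipal, or $|\xi|\ge1/(\sqrt\eta L)$.** Siegel–Walfisz and partial summation give
$$\sum_{x^{\sqrt\eta}\le p\le x^2}\frac{\chi(p)p^\xi}p=1_{\chi=1}\int_{\sqrt\eta L}^{2L}e^{\xi s}\frac{ds}s+o(1)=O(1).$$
For $|w|=1$ we have $|1+w|\le(3+\Re w)/2$. Use this for $p\ge x^{\sqrt\eta}$, and the trivial bound $2$ for smaller $p$. Then
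$$\|(Z_1Z_2)^{-1}\|\ll\exp\Big(\sum_{z\le p\le x^2}\frac{|1+\chi(p)p^\xi|}p\Big)\ll\Big(\frac u{\sqrt\eta}\Big)^2\eta^{-3/4}=u^2\eta^{-7/4}.$$
Now $G$ is $(Z_1Z_2)^{-k-1}$ times a polynomial of weight $2k+2$. Truncating the variables of that polynomial by (4.3) gives
$$G=O^*\big(u^{O(1)}\eta^{-7(k+1)/4}(\eta L)^{2k+2}\big),$$
which is within (4.2). In part (a), $k$ integrations by parts give $\Phi(\ell)\ll|\xi|^{-k}\ell^{k+1}$. Hence $\|J\|\ll L^{2k+2}\eta^{k/2}$, which is also within (4.2).

**Case 2: $\chi=1$ and $L^{-k}\le|\xi|<1/(\sqrt\eta L)$.** Repeated integration by parts gives
$$\xi^{2k+1}\Phi(\ell)=e^{\xi\ell}Q_1(\xi\ell)+Q_2(\xi\ell),$$
where $Q_1,Q_2$ are polynomials of degree at most $k$ that depend only on $k$. Since $\Lambda_1=e^{\xi\partial}\Lambda_2$, we get $\xi^{2k+1}J=Q_1(\xi\partial)\Lambda_1+Q_2(\xi\partial)\Lambda_2$. Therefore
$$\mathcal N=\xi^{2k+1}(Z_1Z_2)^{k+1}(G+J)$$
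is a universal polynomial in $\xi$ and the $\partial^iZ_j$, of degree $2k+2$ and weight $1$.

Introduce indeterminates $\zeta_0,\zeta_1,\dots$ with $\partial\zeta_i=\zeta_{i+1}$. In $\mathcal N$, substitute $\zeta_i$ for $\partial^iZ_2$ and $e^{\xi\partial}\zeta_i$ for $\partial^iZ_1$. The result is a series $\mathcal N^*\in\mathbb Q[\zeta_0,\zeta_1,\dots][[\xi]]$ of the same degree and weight.

*Claim. Every monomial of $\mathcal N^*$ has $\xi$-degree $2k+1+m$ with $m\ge0$. If $m\le k$, the monomial is divisible by $\zeta_0^{k+1-m}$.*

To prove the claim, put $\lambda=\zeta_1/\zeta_0$. The operator $e^{\xi\partial}$ is a ring homomorphism commuting with $\partial$. So $G+J$ corresponds to the formal series
$$(e^{\xi\partial}\partial^k\lambda)(\partial^k\lambda)+\Phi(\partial)\lambda.$$
Put $a=k+m+1$ and $b=k+1$. By the beta integral, the coefficient of $\xi^m/m!$ in this series is
$$(\partial^{a-1}\lambda)(\partial^{b-1}\lambda)+\frac{(a-1)!\,(b-1)!}{(a+b-1)!}\,\partial^{a+b-1}\lambda.\tag{4.4}$$

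Identify $\zeta_j/(j!\,\zeta_0)$ with the $j$th elementary symmetric function $e_j$ of variables $t_1,t_2,\dots$. The logarithmic derivative in $T$ of $\sum e_jT^j=\zeta_0^{-1}e^{T\partial}\zeta_0$ is $e^{T\partial}\lambda$. Newton's identities therefore give
$$\partial^{a-1}\lambda=(-1)^{a-1}(a-1)!\sum_it_i^a.$$
Hence (4.4) is a constant multiple of
$$\sum_it_i^a\sum_jt_j^b-\sum_it_i^{a+b}=\sum_{i\ne j}t_i^at_j^b.$$
This symmetric function has degree at most $a$ in each variable, so it has total degree at most $a$ in the $e_j$. Thus (4.4) has a pole of order at most $k+m+1$ in $\zeta_0$.

It follows that in each monomial of the formal series for $G+J$, the exponents of $\xi$ and $\zeta_0$ have sum at least $-k-1$. In each monomial of $(\zeta_0\,e^{\xi\partial}\zeta_0)^{k+1}$, their sum is at least $2k+2$. Multiplying the two series proves the claim.

We return to arithmetic functions. Since $|\xi|^{-1}\le L^k$ and $\widetilde Z_1=e^{\xi\partial}\widetilde Z_2$, (4.3) gives
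$$G+J\equiv\xi^{-2k-1}(Z_1Z_2)^{-k-1}\,\mathcal N^*\big|_{\zeta_i=\partial^i\widetilde Z_2}.$$
The series converges absolutely, and $|\xi|\log y^2\ll\sqrt\eta$. By Taylor's theorem, the terms of $\mathcal N^*$ with $m\ge k+1$ have total norm $\ll u^{O(1)}\eta L\,(|\xi|\eta L)^{3k+2}$. Their contribution to $G+J$ has norm
$$\ll u^{O(1)}L^{2k+2}(|\xi|\eta L)^{k+1}.$$

There are $O(1)$ monomials with $m\le k$. In each, use (4.3) to change $k+1-m$ factors $\widetilde Z_2$ back to $Z_2$, and cancel these against $Z_2^{-k-1}$. What remains has norm
$$\ll u^{O(1)}|\xi|^m(\eta L)^{2k+2+m}\eta^{-(k+1+m)}=u^{O(1)}L^{2k+2}(|\xi|\eta L)^m\eta^{k+1-m}.$$
Since $|\xi|\eta L\le\sqrt\eta$, both bounds are within (4.2). ∎

For $k=m=0$, the claim amounts to Selberg's identity $\Lambda\log+\Lambda*\Lambda=\mu*\log^2$.

## 5. An eighth moment

From now on we assume H($\varepsilon$). With $A$ as in Theorem 1, put $\mathcal L=L^{A+3}$. The letter $C$ denotes an **absolute** constant, which may change from line to line.

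Fix a smooth function $W_0\ge0$ supported in $[-1,1]$ with integral $1$. Let $W_r$ be the $r$-fold convolution of $s\mapsto\mathcal LW_0(\mathcal Ls)$, and put $P_{r,v}=P[W_r(\cdot-v)]$. For $L/9\le v\le2L/3$, define
$$f_v=\tfrac12\big(P_{2,v}-P_{1,v/2}*P_{1,v/2}\big),\qquad F_v(t,\psi)=e^{-v}\sum_nf_v(n)\psi(n)n^{it}.$$

A convolution of at most four functions $|f_{v_i}|$ is supported on integers $n=(1+O(1/\mathcal L))e^{\sum v_i}$. These have at most eight prime factors, all exceeding $x^{1/20}$. Such a convolution is therefore $O(\mathcal L^C)$ pointwise. We record two further facts.

**(F1)** *If $v=v_1+\dots+v_4=L+O(\log L)$, then $f_{v_1}*\dots*f_{v_4}$ is distributed and is $\equiv-P_{8,v}$.*

Indeed, Theorem 6(a) gives $f_{v_i}\equiv P_{2,v_i}$, and three more applications give the congruence. Lemma 5(b) applies to each of the 16 terms of the expansion, always with the same $U$. Their coefficients sum to zero, so the convolution is distributed.

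**(F2)** *Let $4v_0=L+O(\log L)$ and $\gamma=f_{v_0}*f_{v_0}$. If $\chi$ is small and nonprincipal and $|t|\le L^{O(1)}$, then $(\gamma\chi n^{it})*\gamma$ is both null and distributed.*

This follows from Theorem 6(b) and Lemma 5(a), after absorbing $n^{it}$ into the bumps.

**Proposition 7.** *Let $x\le X\le xL^{O(1)}$, $v_0=\frac14\log X$ and $\mathcal L\le K\le L^{O(1)}$. Suppose that $qT=X/\sqrt K$ with $T\ge1$, and that either $q\le L^{O(1)}$ or (Z) holds. Then*
$$I_q(T):=\sum_{\psi\bmod q}\int_{-T}^T|F_{v_0}(t,\psi)|^8dt\ll\mathcal L^CK^{-1/20}.$$

*Proof.* We write $\int$ for the sum over $\psi$ together with the integral over $t$. By (2.1), for $r\le4$ and any $T\ge1$,
$$\int|F_{v_1}\cdots F_{v_r}|^2\ll\mathcal L^C\big(1+qTe^{-\sum v_i}\big).\tag{5.1}$$

*A pointwise bound.* Let $U=W_r(\cdot-v)$ and $\widetilde U(s)=\int U(w)e^{sw}dw$. The explicit formula expresses $\sum_nP[U](n)\psi(n)n^{it}$ as $1_{\psi=\psi_0}\widetilde U(1+it)$, minus the sum of $\widetilde U(s+it)$ over the nontrivial zeros $s$, plus $O(e^vL^{-\infty})$. We have $\widetilde U(s)\ll e^{v\Re s}(1+|\Im s|/\mathcal L)^{-2}$, so by (2.3) the zeros contribute $O(e^vL^{-\infty})$. The main terms from the two parts of $f_{v_0}$ cancel. Hence
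$$F_{v_0}(t,\psi)\ll L^{-\infty}\qquad(|t|\le T).\tag{5.2}$$

*Changing the lengths of the factors.* Put $\Pi=F_{v_0}^4$. We claim that whenever $v_1+\dots+v_4=4v_0$,
$$\int|F_{v_1}F_{v_2}F_{v_3}F_{v_4}-\Pi|^2\ll\mathcal L^CK^{-1/2}.\tag{5.3}$$
By (F1), the function $H=f_{v_1}*\dots*f_{v_4}-f_{v_0}^{*4}$ is both null and distributed. Inserting the Fejér kernel bounds the left side of (5.3) by a constant times
$$\frac{qT}{X^2}\sum_{\substack{n\equiv m\ (q)\\(m,q)=1}}H(n)H(m)\Big(1-\frac T2\Big|\log\frac nm\Big|\Big)_+.$$
The diagonal contributes $O(\mathcal L^CK^{-1/2})$.

Off the diagonal, $n=m+jq$ with $0<|j|\ll\sqrt K$. For each $j$ we drop the condition $(m,q)=1$, at a cost $O(X\mathcal L^Cx^{-1/20})$ in the sum. The last factor has bounded variation in $m$, so Lemma 4 bounds the sum over $m$ by $O(xL^{-\infty})$. This proves (5.3).

*An exceptional set.* Let $\ell=\frac12\log K$, let $\mathcal S=(v_0+\ell\mathbb Z)\cap[v_0,2v_0)$, and let $v^*=\ell+\max\mathcal S$. Thus $2v_0\le v^*<2v_0+\ell$. For $s\in\mathcal S$, put $s'=(3v_0-s)/2$ and consider the two products
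$$F_sF_{v_0}F_{s'}^2,\qquad F_{s+\ell}F_{v_0-\ell}F_{s'}^2.$$
Let $\mathcal E$ be the set of $(t,\psi)$ at which one of these $O(L)$ products differs from $\Pi$ by at least $|\Pi|/2$. By (5.3), $\int_{\mathcal E}|\Pi|^2\ll\mathcal L^CK^{-1/2}$. Outside $\mathcal E$ all the factors are nonzero, and
$$|F_{s+\ell}|\,|F_{v_0-\ell}|\ge\tfrac13|F_s|\,|F_{v_0}|\qquad(s\in\mathcal S).\tag{5.4}$$
We cover the complement of $\mathcal E$ by three sets.

(i) *Points where $|F_{v_0}|\le3e^{-\ell/20}|F_{v_0-\ell}|$.* Since $e^{4v_0-\ell}=qT$, (5.1) bounds their contribution to $\int|\Pi|^2$ by
$$9e^{-\ell/10}\int|F_{v_0}^3F_{v_0-\ell}|^2\ll\mathcal L^CK^{-1/20}.$$

(ii) *Points where (i) fails and $|\Pi|\le X^{-1/10}$.* Here (5.4) gives $|F_{s+\ell}|\ge e^{-\ell/20}|F_s|$ for all $s\in\mathcal S$. Hence
$$|\Pi|\le e^{(v^*-v_0)/5}|F_{v^*}|^4\le X^{1/20}K^{1/10}|F_{v^*}|^4.$$
So $|\Pi|^2\le X^{-1/20}K^{1/10}|F_{v^*}|^4$. By (5.1), the contribution is $O(L^{-\infty})$.

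(iii) *Points where $|\Pi|>X^{-1/10}$.* Take any $R$ well-spaced points of this set. Applying (2.2) to $F_{v_0}^3$, which has length $\asymp X^{3/4}$, gives
$$\sum|F_{v_0}|^6\ll\mathcal L^C(1+RX^{-1/4}).$$
Each summand exceeds $X^{-3/20}$, so the term containing $R$ can be absorbed on the left. Hence the integral of $|F_{v_0}|^6$ over this set is $O(\mathcal L^C)$. By (5.2), the contribution to $\int|\Pi|^2$ is $O(L^{-\infty})$. ∎

## 6. From one shift to many

Put $g_v(n)=(\theta-\theta^\sharp)(n)\,W_8(\log n-v)$.

**Proposition 8.** *Let $\kappa$ and $h$ be as in either case of Theorem 1, and let $L-\log\mathcal L-1\le v,v'\le L+O(1)$. Then*
$$\sum_{m-\kappa n=h}g_v(n)g_{v'}(m)\ll x\mathcal L^{-3}.$$

*Proof.* Let $D$ be a large fixed power of $\mathcal L$, to be chosen at the end. Put
$$K=D^{200},\qquad X=e^{v'}K,\qquad v_0=\tfrac14\log X,\qquad M=\sqrt X/K,$$
$$\gamma=f_{v_0}^{*2},\qquad\gamma_1=f_{v'/2-v_0}^{*2},\qquad\gamma_2=f_{v/2-v_0}^{*2}.$$
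The functions $\gamma,\gamma_1,\gamma_2$ are supported on integers of size $(1+o(1))\sqrt X$, $(1+o(1))M$ and $O(\mathcal LM)$ respectively. We extend them by zero to $\mathbb Z$.

By Lemma 3 and (F1), we have $g_{v'}\equiv-\gamma_1*\gamma$ and $g_v\equiv-\gamma_2*\gamma$. All four of these functions are distributed. Two applications of Lemma 4 show that our sum equals
$$S=\sum_{ad-\kappa bc=h}\gamma_1(a)\gamma_2(b)\gamma(c)\gamma(d)$$
up to $O(xL^{-\infty})$.

**Step 1: Cauchy's inequality.** Rename $\kappa b$ as $b$. For given $(a,b)$, the integer solutions of $ad-bc=h$ form at most $\gcd(a,b)$ orbits under $(c,d)\mapsto(c+a,d+b)$. So $O(\mathcal L^2M^2)$ orbits occur in $S$.

Fix a smooth $w\ge0$ supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$. Cauchy's inequality over the orbits gives
$$|S|^2\ll\mathcal L^CM^2\,\mathcal T,\qquad\mathcal T=\sum_{a,b\in\mathbb Z}w\Big(\frac aM\Big)\sum_{\text{orbits }\mathcal O}\Big(\sum_{(c,d)\in\mathcal O}\gamma(c)\gamma(d)\Big)^2.\tag{6.1}$$
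Expanding the square gives $\mathcal T=\sum_j\mathcal T_j$, where
$$\mathcal T_j=\sum_{ad-bc=h}w\Big(\frac aM\Big)\gamma(c)\gamma(d)\gamma(c+ja)\gamma(d+jb).$$
Only $|j|\ll K$ occur. Writing $m=ad$, we have for every $j$
$$\mathcal T_j\ll\mathcal L^C\Big(\sum_{m\ll x,\ m\ne h}\tau(m)\tau(|m-h|)+\tau(|h|)\sqrt X\Big)\ll x\mathcal L^C.$$
Fix a smooth $\omega$ equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Then
$$\mathcal T=\sum_j\omega(jD/K)\,\mathcal T_j+O(xK\mathcal L^C/D).\tag{6.2}$$

**Step 2: removing the congruence.** For $j\ne0$, put $c'=c+ja$ and $d'=d+jb$. This is a bijection onto the solutions of
$$c'd-cd'=jh,\qquad c'\equiv c,\quad d'\equiv d\pmod j.$$
On the support of $\gamma$ all four variables are coprime to $j$, so the second congruence follows from the first. Hence
$$\mathcal T_j=\frac1{\varphi(|j|)}\sum_{\chi\bmod|j|}\ \sum_{c'd-cd'=jh}\chi(c')\overline\chi(c)\,w\Big(\frac{c'-c}{jM}\Big)\gamma(c)\gamma(d)\gamma(c')\gamma(d').\tag{6.3}$$
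Since $|\gamma|*|\gamma|\ll\mathcal L^C$, the inner sum is $O(X\mathcal L^C)$ even with absolute values.

Let $\chi$ be nonprincipal and $|j|\ge K/D$. For $c,c'\asymp\sqrt X$, the derivatives of order $N$ of the factor $w$ with respect to $\log c$ and $\log c'$ are $O_N(D^N)$. By Fourier inversion, this factor is a superposition of functions $c^{it_1}c'^{\,it_2}$ with $|t_i|\le D^2$, of total mass $L^{O(1)}$, up to an error $O(L^{-\infty})$. The inner sum thus becomes a superposition of the sums
$$\sum_{n'-n''=jh}\big((\gamma\chi n^{it_2})*\gamma\big)(n')\,\big((\gamma\overline\chi n^{it_1})*\gamma\big)(n'').$$
Each is $O(xL^{-\infty})$ by (F2) and Lemma 4. So only the principal character in (6.3) matters.

**Step 3: summing over $j$.** Use the identity
$$\frac1{\varphi(|j|)}=\frac1{|j|}\sum_{r\mid j}\frac{\mu^2(r)}{\varphi(r)}.$$
By the trivial bound for the inner sum in (6.3), the terms with $r>D$ contribute $O(X\mathcal L^C/D)$ to (6.2). Since $X\ll xK$, we obtain
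$$\mathcal T=\sum_{r\le D}\frac{\mu^2(r)}{\varphi(r)}\,\mathcal U_r+O(xK\mathcal L^C/D).\tag{6.4}$$
Here, with $q=r|h|$,
$$\mathcal U_r=\sum_{c'd\equiv cd'\ (q)}\Omega\,\gamma(c)\gamma(d)\gamma(c')\gamma(d'),\qquad\Omega=\frac{\omega(jD/K)}{|j|}\,w\Big(\frac{c'-c}{jM}\Big),$$
and $j=(c'd-cd')/h$ is now regarded as a smooth function of the four variables.

If $(c'd,q)>1$, then $c'd$ is divisible by one of the at most 20 prime factors of $h$ that exceed $x^{1/20}$. These terms contribute $O(xL^{-\infty})$. For the remaining terms we detect the congruence with characters $\psi$ modulo $q$.

Put $\sigma=|h|/x\le1$, and use the coordinates
$$s_1=\log c,\qquad s_2=\log c',\qquad s_3=\log d,\qquad s_4=\frac1\sigma\log\frac{c'd}{cd'}.$$
Then $j=h^{-1}e^{s_2+s_3}(1-e^{-\sigma s_4})$. Multiply $\Omega$ by fixed smooth cutoffs that confine $s_i-\frac12\log X$ (for $i\le3$) and $\sigma s_4$ to $[-1,1]$. We take them equal to $1$ near $0$, so $\mathcal U_r$ is unchanged.

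On the resulting support we have $K/D\le|j|\ll K$ and $|j|\asymp X|s_4|/x$. Hence $s_4\ll\mathcal L$. Every derivative of $j$ is $O(K)$ there, so the derivatives of $\Omega$ of order $N$ are $O_N(D^{N+1}/K)$. The Fourier transform of $\Omega$ in $(s_1,\dots,s_4)$ therefore satisfies
$$\widehat\Omega(\mathbf t)\ll\frac{\mathcal LD}K\Big(1+\frac{|\mathbf t|}D\Big)^{-20}.$$

Fourier inversion separates the four variables. Write $t=t_4/\sigma$ and $F(t)=F_{v_0}(t,\psi)$. Up to the negligible terms above,
$$\mathcal U_r\ll\frac{X^2}{\varphi(q)}\sum_{\psi\bmod q}\int_{\mathbb R^4}|\widehat\Omega(\mathbf t)|\,\big|F(t-t_1)F(t+t_2)F(t+t_3)F(t)\big|^2d\mathbf t.$$
By Hölder's inequality, the last factor, summed over $\psi$ and integrated over $|\mathbf t|\le R$, is $O(R^3\sigma I_q(2R/\sigma))$. Also $X^2\sigma/\varphi(q)\ll xK^2L$. Splitting the range $|\mathbf t|>D^2$ dyadically gives
$$\mathcal U_r\ll xK\mathcal L^2D\Big(D^6I_q(2D^2/\sigma)+\sum_{R=2^iD^2,\ i\ge1}R^3(D/R)^{20}I_q(2R/\sigma)\Big)+xL^{-\infty}.$$

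We have $2qD^2/\sigma\le2D^3x\le X/\sqrt K$. Also $q\le L^{O(1)}$ when $|h|\le L^B$. So Proposition 7 applies in both cases of Theorem 1, and it gives
$$I_q(2D^2/\sigma)\ll\mathcal L^CD^{-10}.$$
For the other terms, (5.1) gives $I_q(2R/\sigma)\ll\mathcal L^CR$. Hence $\mathcal U_r\ll xK\mathcal L^CD^{-3}$.

By (6.4), $\mathcal T\ll xK\mathcal L^C/D$. Since $M^2\ll x/K$, (6.1) gives
$$|S|^2\ll x^2\mathcal L^C/D.$$
The exponent $C$ is absolute, so we may choose $D=\mathcal L^{C+6}$. ∎

## 7. Proof of Theorem 1

Let $\mathcal I'$ be the interval of $t\in\mathcal I$ for which both $t$ and $\kappa t+h$ are at least $x/\mathcal L$. Up to $O(xL^2/\mathcal L)$, the sum in Theorem 1 equals
$$\sum_{n\in\mathcal I'}\theta(n)\theta(\kappa n+h).$$
Write $\theta=\theta^\sharp+g$ in both factors.

**The mixed terms.** On the intervals concerned, $\theta^\sharp$ is null by Lemma 3 and $g$ is distributed by Lemma 5. By Lemma 4, both mixed terms are $O(xL^{-\infty})$.

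**The main term.** The fundamental lemma with level $y$ gives
$$\sum_{n\in\mathcal I'}\theta^\sharp(n)\theta^\sharp(\kappa n+h)=|\mathcal I'|\prod_{p<z}\Big(1-\frac{\nu_p}p\Big)\Big(1-\frac1p\Big)^{-2}+O(xL^{-\infty}).$$
If $\nu_p=p$ for some $p<z$, then the sum and the product both vanish. The omitted Euler factors have product $1+O(L/z)$, and $\mathfrak S(\kappa,h)\ll L$. So this term is $\mathfrak S(\kappa,h)|\mathcal I|+O(xL/\mathcal L)$.

**The remaining term.** We have
$$1_{\mathcal I'}(n)=\int_{\log\mathcal I'}W_8(\log n-v)\,dv$$
for all but $O(x/\mathcal L)$ integers $n$, and both sides always lie in $[0,1]$. Let
$$\mathcal V=[L-\log\mathcal L-1,\ L+\log(|\kappa|+1)+1].$$
The integral $\int_{\mathcal V}W_8(\log m-v')\,dv'$ also lies in $[0,1]$, and it equals $1$ when $m=\kappa n+h$ with $n\in\mathcal I'$. Since $g\ll L$,
$$\sum_{n\in\mathcal I'}g(n)g(\kappa n+h)=\int_{\log\mathcal I'}\int_{\mathcal V}\ \sum_{m-\kappa n=h}g_v(n)g_{v'}(m)\,dv'\,dv+O(xL^2/\mathcal L).$$
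Both ranges of integration have length $O(\log\mathcal L)$. By Proposition 8, the double integral is $O(x/\mathcal L)$.

Since $\mathcal L=L^{A+3}$, all the errors are $O(xL^{-A})$. This proves Theorem 1. ∎
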